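\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1.3in,bottom=1.3in,left=1.1in,right=0.9in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Ex{\mathbb E}
\def\Prob{\mathbb P}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\one{\mathbf 1}
\def\tmix{t_{\mathrm{mix}}}
\def\TV{\mathrm{TV}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\parindent=0pt

\title{Hook modules and the mixing time of random walks on the finite unitriangular groups}
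\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be the group of lower unitriangular $n\times n$-matrices over $\Z/m\Z$. We show that the random walk which adds a row to, or subtracts it from, the next row needs order $nm^2\log n+n^2\log m$ steps to mix, uniformly in $n$ and $m$. For $m\geqslant C\sqrt n$ we prove cutoff and find the limit profile. Moreover we show that the walk over $\F_q$ which adds random multiples of rows needs order $n^2$ steps, uniformly in $q$, and has cutoff at $2n^2$ steps if $q/n\to\infty$. The proofs rest on the monomial action of $U$ on the supercharacter modules with one main condition.
\end{abstract}

\section{Introduction}

Let $n\geqslant 2$, let $R$ be the ring $\Z/m\Z$ ($m\geqslant 2$) or the finite field $\F_q$, and let $U=U_n(R)$ be the group of lower unitriangular $n\times n$-matrices over $R$. Give each index $k=1,\ldots,n-1$ its own Poisson clock of rate one, and start from the identity matrix. Whenever clock $k$ rings, draw $\alpha\in R$ from a symmetric probability measure $\nu$ and add $\alpha$ times row $k$ to row $k+1$. This defines a random walk $X(t)$ on $U$, which takes on average $n-1$ steps per unit of time. We call it the {\bf simple walk} if $R=\Z/m\Z$ and $\alpha=\pm1$, and the {\bf uniform walk} if $R=\F_q$ and $\alpha$ is uniformly distributed. Let $D(t)$ be the total variation distance between the law of $X(t)$ and the uniform measure $\pi$ on $U$. The {\bf mixing time} $\tmix$ is the least $t$ with $D(t)\leqslant 1/4$. All bounds below are given in this time scale, so they have to be multiplied by $n-1$ to count steps.

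\smallskip

The problem of finding the order of $\tmix$ for the simple walk, as a function of both $n$ and $m$, goes back to Stong \cite{stong} and to Arias-Castro, Diaconis and Stanley \cite{ads}. For fixed $n$ the order is $m^2$ by Diaconis and Saloff-Coste \cite{dsc}. Stong obtained bounds polynomial in $n$ from eigenvalue estimates. The supercharacters of Andr\'e \cite{andre} and Yan \cite{yan} were applied in \cite{ads} and by Nestoridi \cite{nestoridi}, through a comparison with a walk which is constant on superclasses. Peres and Sly \cite{ps} proved that the order is $n$ for $m=2$. The best general bound known to us is
\[
\tmix=O(m^2\log n+n\,m^{o(1)}),
\]
due to Nestoridi and Sly \cite{ns}. It leaves the order undetermined when $m$ grows and the second term dominates.

\smallskip

Our first main result (\ref{order}) determines the order in all cases. With absolute implied constants,
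\[
\tmix\asymp m^2\log n+n\log m\qquad\text{for all } n,m\geqslant 2 .
\]
The two terms are comparable when $m$ is of order $\sqrt n$. We show in (\ref{profile}) that for $m\geqslant C\sqrt n$ the walk has {\bf cutoff}, that is, $D(t)$ falls from $1-o(1)$ to $o(1)$ within a time $o(\tmix)$ as $n\to\infty$, and we compute the limit of $D(t)$ during this fall.

\smallskip

For the uniform walk, Coppersmith and Pak \cite{cp} proved $\tmix=O(n)$ if $q$ is at least of order $n^2$. Peres and Sly extended their argument to prime $q$, with a bound which grows with $q$. Our second main result (\ref{orderq}) closes the gap between these ranges:
\[
\tmix\asymp n\qquad\text{for all } n\geqslant 2 \text{ and all prime powers } q .
\]
As a consequence we obtain cutoff at time $2n$ if $q/n\to\infty$. If $q/n^2\to\infty$, the limit profile is a Tracy-Widom distribution (\ref{cutoffq}). We do not decide whether cutoff occurs for smaller $m$ or $q$. In particular we leave this question open for $R=\F_2$, where Ganguly and Martinelli \cite{gm} have proved cutoff for a bounded number of columns.

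\smallskip

Our language of hooks is taken from the work of Dipper and Guo \cite{dg} on constituents of minimal degree in supercharacters. Following Yan and Jedlitschky, they replace a supercharacter by a module with a monomial basis, on which root subgroups act by truncated column operations along hooks, and they read off its structure from these operations. The operators whose eigenvalues we estimate fit the same description. Conditioning on one row after another, as in \cite{ps} and \cite{ns}, reduces our problem to modules with a single hook. The main new step is Theorem \ref{gap}: on a hook of length $d$ the Laplacian of the simple walk is at least $c\,m^{-2/d}$, where $c>0$ depends neither on $d$ nor on $m$. The exponent $2/d$ is the one found by Diaconis and Hough \cite{dh} for the mixing of a single entry when $d$ is fixed. The case $d=2$ is the known eigenvalue bound for the Heisenberg group (see \cite{bdhmw}), and the case $m=2$ corresponds to the spectral gap of the East model \cite{ad}. The mixing time requires a constant which serves for all $d$ and $m$ at once.

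\medskip

We use the following notation. The letters $c$ and $C$, with or without indices, denote positive absolute constants. Those without an index may change from line to line. We fix an additive map $\tau:R\to\R/\Z$, namely $\tau(b)=b/m$ for $R=\Z/m\Z$ and any nonzero additive map for $R=\F_q$, and we put $\theta(b)=\exp(2\pi\sqrt{-1}\,\tau(b))$. In both cases the characters of $(R^k,+)$ are the maps $y\mapsto\theta(\xi\cdot y)$, $\xi\in R^k$. The {\bf size} $|b|$ of $b\in R$ is the distance from $\tau(b)$ to $0$ in $\R/\Z$. It satisfies the triangle inequality, $|{-b}|=|b|$, and $|sb|=s|b|$ for positive integers $s$ with $s|b|\leqslant 1/2$. The complex number $\theta(b)-1$ has modulus at least $4|b|$. Spaces of functions on finite sets carry the inner product of the counting measure, and $\one$ is the constant function $1$.

\section{Hook modules}

\begin{Defn}\label{hook}
Let $d\geqslant 1$ and $0\neq a\in R$. Set $\cO_{d,a}=\{z\in R^d\,|\,z_1=a\}$, and let $e_1,\ldots,e_d$ be the natural basis of $R^d$. The {\bf hook module} $H_{d,a}$ of {\bf length} $d$ is the space of complex functions on $\cO_{d,a}$, together with the unitary operators $g_k(\alpha)$, $\alpha\in R$, given by
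\[
(g_k(\alpha)f)(z)=f(z+\alpha z_ke_{k+1})\quad(1\leqslant k<d),\qquad
(g_d(\alpha)f)(z)=\theta(\alpha z_d)f(z).
\]
\end{Defn}

\begin{Remark}
For $R=\F_q$ these are the monomial matrices by which the simple root subgroups act on the orbit module of a verge with the single main condition $(i,j)$, where $i-j=d$; see \cite[2.9 and 3.8]{dg}. Up to alternating signs, $z_1$ is the entry at the main condition and $z_2,\ldots,z_d$ are the entries on the hook arm. For $k<d$ the operator $g_k(\alpha)$ is a truncated column operation. The last operation is cut off at the diagonal, and only its scalar factor remains. We need nothing beyond the formulas in \ref{hook}, which make sense over $\Z/m\Z$ as well.
\end{Remark}

\begin{Defn}
Put $P_k=\sum_\alpha\nu(\alpha)g_k(\alpha)$. The {\bf Laplacian} of $H_{d,a}$ is $\Delta=\sum_{k=1}^d(1-P_k)$. We denote by $\lambda_d$ the smallest eigenvalue of $\Delta$ on any of the modules $H_{d,a}$, $a\neq0$.
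\end{Defn}

Since $\nu$ is symmetric, $\Delta$ is self-adjoint, and
\begin{equation}\label{form}
\langle f,\Delta f\rangle=\frac12\sum_{k=1}^d\sum_{\alpha\in R}\nu(\alpha)\,\|g_k(\alpha)f-f\|^2 .
\end{equation}
The operator $1-P_d$ is multiplication by $v(z_d)$, where $v(b)=1-\sum_\alpha\nu(\alpha)\theta(\alpha b)$ is real and nonnegative.

\medskip

Next we explain how hook modules arise from the walk. Fix $2\leqslant i\leqslant n$, and let
\[
Y_i(t)=(X_{i1}(t),\ldots,X_{i,i-1}(t))\in R^{i-1}
\]
be the part of row $i$ below the diagonal. Let $\cF_i$ be the $\sigma$-field generated by the clocks $1,\ldots,i-2$ and their coefficients. It determines the rows $1,\ldots,i-1$ at all times.

Let $0\neq\xi\in R^{i-1}$ have first nonzero entry $\xi_j=a$. We call $d=i-j$ the {\bf length} of $\xi$. Extend $\xi$ by zeros to a column vector in $R^n$ and put $Z(t)=X(t)\xi$. A ring of clock $k$ with coefficient $\alpha$ adds $\alpha Z_k$ to $Z_{k+1}$. As $X(t)$ is lower unitriangular, $Z_j(t)=a$ for all $t$. Hence
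\[
z(t)=(Z_j(t),\ldots,Z_{i-1}(t))
\]
is an $\cF_i$-measurable Markov chain on $\cO_{d,a}$ with generator $-\sum_{k<d}(1-P_k)$. Here $P_k$ belongs to clock $j+k-1$, and $z(0)=(\xi_j,\ldots,\xi_{i-1})$. Moreover
\begin{equation}\label{sum}
\xi\cdot Y_i(t)=Z_i(t)=\sum_s\alpha_s\,z_d(s),
\end{equation}
where $s$ runs through the rings of clock $i-1$ up to time $t$, and $\alpha_s$ is the coefficient drawn at time $s$.

\begin{Lemma}\label{fourier}
Put $\beta(\xi)=\Ex[\theta(\xi\cdot Y_i(t))\,|\,\cF_i]$. Then $0\leqslant\beta(\xi)\leqslant1$, and
\[
\sum_{\xi\text{ of length }d}\Ex\,\beta(\xi)\leqslant |R|^d e^{-t\lambda_d}.
\]
\end{Lemma}
\begin{proof}
Clock $i-1$ and its coefficients are independent of $\cF_i$. So (\ref{sum}) and the exponential formula for Poisson processes give
\[
\beta(\xi)=\exp\Big(-\int_0^tv(z_d(s))\,ds\Big)\in[0,1].
\]
By the Feynman-Kac formula, $\Ex\,\beta(\xi)=(e^{-t\Delta}\one)(z(0))$. For fixed $d$ and $a$ the vector $z(0)$ runs through $\cO_{d,a}$, and the corresponding terms add up to $\langle\one,e^{-t\Delta}\one\rangle\leqslant|R|^{d-1}e^{-t\lambda_d}$. Now sum over $a$.
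\end{proof}

\begin{Lemma}\label{rows}
For $2\leqslant i\leqslant n$ let $\rho_i$ be a probability measure on $R^{i-1}$, and let $\cG_i\supseteq\cF_i$ be a $\sigma$-field. Then
\[
\|\Law X(t)-\rho_2\otimes\cdots\otimes\rho_n\|_{\TV}\leqslant\sum_{i=2}^n\Ex\,\|\Law(Y_i(t)\,|\,\cG_i)-\rho_i\|_{\TV}.
\]
\end{Lemma}
\begin{proof}
The rows $Y_2,\ldots,Y_{i-1}$ are $\cG_i$-measurable. By convexity the $i$-th summand therefore bounds the distance between $\Law(Y_2,\ldots,Y_i)$ and $\Law(Y_2,\ldots,Y_{i-1})\otimes\rho_i$. Replace the rows one at a time, beginning with the last.
\end{proof}

The entries $X_{i,i-1}(t)$, $2\leqslant i\leqslant n$, are independent random walks on $R$ with step distribution $\nu$. Let $\bar D(t)$ be the total variation distance between their joint law and the uniform measure on $R^{n-1}$. It accounts for the hooks of length one:

\begin{Prop}\label{reduction}
For all $t\geqslant 0$ we have
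\[
0\leqslant D(t)-\bar D(t)\leqslant\frac n2\Big(\sum_{d=2}^{n-1}|R|^de^{-t\lambda_d}\Big)^{1/2}.
\]
\end{Prop}
\begin{proof}
The first inequality holds because projections do not increase total variation distance. Let $\rho_i$ be the product of the uniform measure on $R^{i-2}$ and the law of $X_{i,i-1}(t)$. Then $\|\rho_2\otimes\cdots\otimes\rho_n-\pi\|_{\TV}=\bar D(t)$.

Since $X_{i,i-1}(t)$ is independent of $\cF_i$, the measures $\rho_i$ and $\Law(Y_i(t)\,|\,\cF_i)$ have the same Fourier coefficients at $\xi=0$ and at all $\xi$ of length one. The other Fourier coefficients of $\rho_i$ vanish. By the Cauchy-Schwarz inequality and Plancherel's formula,
\[
4\,\|\Law(Y_i(t)\,|\,\cF_i)-\rho_i\|_{\TV}^2\leqslant\sum_{\xi\text{ of length}\,\geqslant2}\beta(\xi)^2\leqslant\sum_{\xi\text{ of length}\,\geqslant2}\beta(\xi).
\]
Take expectations, and apply \ref{fourier}, Jensen's inequality and \ref{rows}.
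\end{proof}

\section{The smallest eigenvalue on a hook module}

In this section we fix $d\geqslant 1$ and $a\in R$ with $|a|>0$, and write $\cO=\cO_{d,a}$. For $k<d$ let $\gamma_k$ be the permutation $z\mapsto z+z_ke_{k+1}$ of $\cO$. Let $f\in H_{d,a}$ with $\|f\|=1$, and put
\[
\cE_k=\|g_k(1)f-f\|^2,\qquad\cE=\cE_1+\cdots+\cE_d .
\]
The {\bf mass} of a subset of $\cO$ is the squared norm of the restriction of $f$ to it. We are looking for a lower bound for $\cE$. The simplest case shows how to proceed.

\begin{Example}
Let $m=2$, and let $A_k$ consist of the vectors in $\cO$ whose last nonzero entry is $z_k$. Suppose that $\cE$ is very small. As $g_d(1)$ acts by $-1$ on $A_d$, this set has little mass. As $\gamma_k$ moves $A_k$ into $A_{k+1}$, the same holds for $A_{d-1}$, $A_{d-2}$, and so on. However, each step loses a constant factor, so this only controls the end of the hook arm.

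Away from the end we add $z_k$ to an arbitrary subset of the next five entries. This produces $32$ disjoint copies of $A_k$, all of nearly the same mass, inside the six sets $A_k,\ldots,A_{k+5}$. Summing over $k$, we see that the sets $A_k$ with $k\leqslant d-5$ cannot hold most of the mass. In this sum each $\cE_l$ occurs a bounded number of times, so nothing is lost as $d$ grows.
\end{Example}

For large $m$ a nonzero entry may be too small to have any effect. We therefore replace ``nonzero'' by thresholds which increase along the hook arm.

\begin{Defn}
Put $r=|a|^{1/d}<1$, $\varepsilon=2^{-8}$ and $\delta_k=\varepsilon r^{d+1-k}$ for $1\leqslant k\leqslant d$. The entry $z_k$ of $z\in\cO$ is {\bf large} if $|z_k|\geqslant\delta_k$. Let $A_k$ be the set of all $z\in\cO$ whose last large entry is $z_k$, and let $\omega_k$ be the mass of $A_k$.
\end{Defn}

Since $\delta_1=\varepsilon|a|$, the entry $z_1$ is always large. Thus the sets $A_k$ partition $\cO$, and $\omega_1+\cdots+\omega_d=1$. Note that $\delta_k\leqslant\varepsilon$ for all $k$.

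\begin{Lemma}\label{multiple}
Let $k<d$ and $b\in R$ with $|b|\geqslant\delta_k$. Put $s=s_k(b)=\lceil2\delta_{k+1}/|b|\rceil$. Then $s\leqslant3/r$ and $|sb|\geqslant2\delta_{k+1}$. If $|b|<2\varepsilon$, then moreover $|jsb|\geqslant2\delta_{k+1}$ for $1\leqslant j\leqslant31$.
\end{Lemma}
\begin{proof}
We have $s\leqslant2/r+1\leqslant3/r$. If $|b|\geqslant2\varepsilon$, then $s=1$ and $|b|\geqslant 2\delta_{k+1}$. Otherwise
\[
2\delta_{k+1}\leqslant s|b|<2\delta_{k+1}+|b|<4\varepsilon=1/64 .
\]
Hence $js|b|<1/2$ and $|jsb|=js|b|$ for $1\leqslant j\leqslant31$.
\end{proof}

The multiplier $s$ depends on the entry $z_k$. This does no harm, because the column operations to the right of $z_k$ leave $z_k$ unchanged:

\begin{Lemma}\label{words}
Let $1\leqslant k\leqslant l<d$, and let $\varphi$ be a permutation of $\cO$. Suppose that on each set $\cO^b=\{z\in\cO\,|\,z_k=b\}$ the map $\varphi$ agrees with a product, which may depend on $b$, of at most $M$ factors from $\gamma_k^{\pm1},\ldots,\gamma_l^{\pm1}$. Then for every $A\subseteq\cO$,
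\[
\mathrm{mass}(A)\leqslant2\,\mathrm{mass}(\varphi(A))+2M^2(\cE_k+\cdots+\cE_l).
\]
\end{Lemma}
\begin{proof}
Each of $\gamma_k,\ldots,\gamma_l$ permutes $\cO^b$. Writing $\|\cdot\|_b$ for the norm of the restriction to $\cO^b$, the triangle inequality gives
\[
\|f\circ\varphi-f\|_b\leqslant M\max_{k\leqslant j\leqslant l}\|f\circ\gamma_j-f\|_b .
\]
Squaring and summing over $b$ yields $\|f\circ\varphi-f\|^2\leqslant M^2(\cE_k+\cdots+\cE_l)$. Finally, the restriction of $f\circ\varphi$ to $A$ has squared norm $\mathrm{mass}(\varphi(A))$.
\end{proof}

We treat first the end of the hook arm, and then the rest.

\begin{Lemma}\label{end}
$\sum_{k>d-5}\omega_k\leqslant Cr^{-2}\cE$.
\end{Lemma}
\begin{proof}
On $A_d$ the number $\theta(z_d)-1$ has modulus at least $4\varepsilon r$. So $\omega_d\leqslant(4\varepsilon r)^{-2}\cE_d$.

Let $k<d$. Let $\varphi$ add $s_k(z_k)z_k$ to $z_{k+1}$ if $z_k$ is large, and fix $z$ otherwise. For $z\in A_k$ we have $|z_{k+1}|<\delta_{k+1}$, so by \ref{multiple} the new entry at position $k+1$ is large. The later entries are unchanged. Thus $\varphi(A_k)\subseteq A_{k+1}$, and \ref{words} gives
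\[
\omega_k\leqslant2\omega_{k+1}+18r^{-2}\cE_k .
\]
The lemma follows by applying this at most four times.
\end{proof}

\begin{Lemma}\label{bulk}
$\sum_{k\leqslant d-5}\omega_k\leqslant\frac38+Cr^{-2}\cE$.
\end{Lemma}
\begin{proof}
Let $1\leqslant k\leqslant d-5$, and let $S_0,\ldots,S_{31}$ be the subsets of $\{k+1,\ldots,k+5\}$. We define permutations $\varphi_0,\ldots,\varphi_{31}$ of $\cO$. For $z\in\cO$ with $z_k=b$ put
\[
\varphi_j(z)=\begin{cases}
z&\text{if }|b|<\delta_k,\\
z+j\,s_k(b)\,b\,e_{k+1}&\text{if }\delta_k\leqslant|b|<2\varepsilon,\\
z+b\sum_{l\in S_j}e_l&\text{if }2\varepsilon\leqslant|b|.
\end{cases}
\]
Only the entries $z_{k+1},\ldots,z_{k+5}$ are changed, so $\varphi_j(A_k)\subseteq A_k\cup\cdots\cup A_{k+5}$.

We claim that the sets $\varphi_j(A_k)$ are pairwise disjoint. Suppose $\varphi_j(z)=\varphi_{j'}(z')$ with $z,z'\in A_k$ and $j>j'$. Then $z_k=z'_k=b$, say, and $|z_l-z'_l|<2\delta_l$ for all $l>k$. There are two cases.

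\smallskip
{\bf Case 1:} $|b|<2\varepsilon$. Then $z'_{k+1}-z_{k+1}=(j-j')s_k(b)b$, which has size at least $2\delta_{k+1}$ by \ref{multiple}. This is a contradiction.

\smallskip
{\bf Case 2:} $|b|\geqslant2\varepsilon$. Choose $l$ in exactly one of $S_j$ and $S_{j'}$. Then $z'_l-z_l=\pm b$ has size at least $2\varepsilon\geqslant2\delta_l$, again a contradiction.

\smallskip
Next we check the hypothesis of \ref{words}. In the first case $\varphi_j$ acts on $\cO^b$ as a power of $\gamma_k$ with exponent at most $93/r$. In the second case it acts on $(z_k,\ldots,z_{k+5})$ as one of $32$ fixed elements of $U_6(\Z)$. This group is generated by the five elementary matrices which induce $\gamma_k,\ldots,\gamma_{k+4}$. So in all cases \ref{words} applies with $l=k+4$ and $M=C/r$. Adding the resulting $32$ inequalities, we obtain
\[
32\,\omega_k\leqslant2(\omega_k+\cdots+\omega_{k+5})+Cr^{-2}(\cE_k+\cdots+\cE_{k+4}).
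\]
Now sum over $k\leqslant d-5$. On the right each $\omega_l$ occurs at most six times and each $\cE_l$ at most five times. Hence $32\sum_{k\leqslant d-5}\omega_k\leqslant12+Cr^{-2}\cE$.
\end{proof}

Adding \ref{end} and \ref{bulk} gives $1\leqslant\frac38+Cr^{-2}\cE$, that is $\cE\geqslant cr^2$. This proves:

\begin{Theorem}\label{gap}
There is an absolute constant $c_0>0$ such that for all $d\geqslant1$, $0\neq a\in R$ and $f\in H_{d,a}$,
\[
\sum_{k=1}^d\|g_k(1)f-f\|^2\geqslant2c_0\,|a|^{2/d}\,\|f\|^2 .
\]
\end{Theorem}

Every nonzero element of $\Z/m\Z$ has size at least $1/m$. So (\ref{form}) implies:

\begin{Cor}\label{gapm}
For the simple walk, $\lambda_d\geqslant c_0\,m^{-2/d}$ for all $d\geqslant1$ and $m\geqslant2$.
\end{Cor}

\begin{Remark}
For $d\geqslant2$, the indicator function of the vector $(a,0,\ldots,0)$ shows that $\lambda_d\leqslant1$. So for $d\geqslant\max(2,\log m)$ the eigenvalue $\lambda_d$ lies between two positive absolute constants.
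\end{Remark}

\section{The mixing time of the simple walk}

In this section $R=\Z/m\Z$ and $X(t)$ is the simple walk. For integers $0\leqslant j\leqslant m/2$ we have
\[
v(\pm j)=1-\cos(2\pi j/m)\geqslant8j^2/m^2 .
\]
We put $\gamma=v(1)$, so $\gamma\leqslant2\pi^2/m^2$. We first show that after a short time only the hooks of length one matter.

\begin{Theorem}\label{abelian}
There is an absolute constant $C_0$ such that
\[
0\leqslant D(t)-\bar D(t)\leqslant\frac1{2n^2}\qquad\text{for }\ t\geqslant C_0\,(n+m\log m)\log m .
\]
\end{Theorem}
\begin{proof}
By \ref{reduction} it suffices to have $m^de^{-t\lambda_d}\leqslant n^{-7}$ for $2\leqslant d<n$. By \ref{gapm} this holds if
\[
c_0t\geqslant m^{2/d}(d\log m+7\log n).
\]
If $d\geqslant\log m$, then $m^{2/d}d\leqslant e^2n$. If $2\leqslant d<\log m$, then $m^{2/d}d\leqslant m\log m$. Moreover
\[
m^{2/d}\log n\leqslant m\log m+m\log(n/m)\leqslant m\log m+n .
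\]
As $\log m\geqslant\log2$, the claim follows.
\end{proof}

The next two lemmas use standard arguments. We include them to make sure that the constants are absolute.

\begin{Lemma}\label{product}
We have $\bar D(t)\leqslant1/8$ for $t\geqslant Cm^2\log n$, and $\bar D(t)>1/4$ for $t\leqslant cm^2\log n$.
\end{Lemma}
\begin{proof}
Each of the $n-1$ independent entries $X_{i,i-1}(t)$ has Fourier coefficients $e^{-tv(b)}$, $b\in R$. Therefore
\[
4\bar D(t)^2\leqslant\Big(1+2\sum_{j\geqslant1}e^{-16tj^2/m^2}\Big)^{n-1}-1,
\]
which gives the first claim.

The sum $\sum_i\theta(X_{i,i-1})$ has mean $(n-1)e^{-\gamma t}$ at time $t$ and mean $0$ under $\pi$. In both cases its variance is at most $n-1$. Chebyshev's inequality yields $\bar D(t)\geqslant1-8e^{2\gamma t}/(n-1)$, which gives the second claim for large $n$. For bounded $n$ we use a single summand, which yields $\bar D(t)\geqslant\frac12e^{-\gamma t}$.
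\end{proof}

\begin{Lemma}\label{count}
If $n\geqslant8$, then $\tmix\geqslant\frac1{48}\,n\log_2m$.
\end{Lemma}
\begin{proof}
Steps whose indices differ by at least two commute. So any $L$ steps can be rearranged, without changing their product, until their indices satisfy $k_{s+1}\geqslant k_s-1$ for all $s$. Indeed, exchanging a pair which violates this lowers the number of inversions of the sequence. Then $(k_s+s)_{s\leqslant L}$ is a weakly increasing sequence in $\{1,\ldots,n+L\}$. There are at most $2^{n+2L}$ such sequences and $2^L$ choices of signs. Hence at most $2^{n+3L+1}$ matrices can be reached in at most $L$ steps.

Let $t=\tmix$. By Markov's inequality, with probability at least $3/4$ the walk takes at most $4(n-1)t$ steps up to time $t$. As $D(t)\leqslant1/4$, the matrices which can be reached in this way make up at least half of $U$. Thus
\[
n+12(n-1)t+2\geqslant\tfrac12n(n-1)\log_2m .
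\]
For $n\geqslant8$ we have $n+2\leqslant\frac14n(n-1)$, and the lemma follows.
\end{proof}

\begin{Theorem}\label{order}
There are absolute constants $c,C>0$ such that the simple walk on $U_n(\Z/m\Z)$ satisfies
\[
c\,(m^2\log n+n\log m)\leqslant\tmix\leqslant C\,(m^2\log n+n\log m)
\]
for all $n,m\geqslant2$.
\end{Theorem}
\begin{proof}
Since $m(\log m)^2\leqslant Cm^2\log n$, the upper bound follows from \ref{abelian} and \ref{product}. The lower bound follows from $D\geqslant\bar D$, \ref{product} and \ref{count}, observing that $n\log m\leqslant Cm^2\log n$ for $n<8$.
\end{proof}

If the first term dominates, Theorem \ref{abelian} gives much more.

\begin{Theorem}\label{profile}
There is an absolute constant $C_1$ with the following property. Let $n\to\infty$ and $m=m(n)\geqslant C_1\sqrt n$. Then for every $x\in\R$,
\[
D\Big(\frac{\log n+x}{2(1-\cos(2\pi/m))}\Big)\longrightarrow\erf\big(\tfrac12e^{-x/2}\big).
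\]
In particular the simple walk has cutoff at time $m^2\log n/(4\pi^2)$.
\end{Theorem}
\begin{proof}
Put $t=(\log n+x)/(2\gamma)$. For large $n$ we have $t\geqslant\frac1{50}m^2\log n$. As $m^2/\log m$ is increasing, $m^2\log n\geqslant C_1^2\,n\log m$ for $n\geqslant C_1^2$. Moreover $m(\log m)^2=o(m^2)$. So if $C_1$ is large enough, \ref{abelian} applies for all large $n$, and we may replace $D$ by $\bar D$.

The density of $X_{i,i-1}(t)$ with respect to the uniform measure on $R$ is $1+h$, where
\[
h(y)=\sum_{b\neq0}e^{-tv(b)}\theta(by).
\]
The terms $b=\pm1$ have coefficient $(e^{-x}/n)^{1/2}$. Since $v(j)/\gamma\geqslant4j^2/\pi^2$ for $2\leqslant j\leqslant m/2$, the other coefficients add up to $O(n^{-4/5})$. Let $y_2,\ldots,y_n$ be independent and uniform in $R$. Then $h(y_i)$ has mean zero and is uniformly $O(n^{-1/2})$, and
\[
(n-1)\,\Ex\,h(y_i)^2\longrightarrow\sigma^2=2e^{-x}.
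\]
By the central limit theorem and the law of large numbers,
\[
\sum_i\log(1+h(y_i))=\sum_ih(y_i)-\frac12\sum_ih(y_i)^2+O(n^{-1/2})
\]
converges in law to a normal variable $G$ with mean $-\sigma^2/2$ and variance $\sigma^2$. Therefore
\[
\bar D(t)=\Ex\Big(1-\prod_i(1+h(y_i))\Big)_+\longrightarrow\Ex(1-e^G)_+=\erf\Big(\frac{\sigma}{2\sqrt2}\Big).\qedhere
\]
\end{proof}

\section{The mixing time of the uniform walk}

From now on $R=\F_q$ and $\nu$ is uniform. Then $P_k$ is the orthogonal projection onto the functions fixed by all $g_k(\alpha)$. In particular $P_d$ is multiplication by the indicator function of $\{z_d=0\}$. If we identify $\cO_{d,a}$ with $\F_q^{d-1}$ by omitting $z_1$, the operators $P_k$ do not depend on $a\neq0$.

\smallskip

Proposition \ref{reduction} only leads to the bound $O(n\log q)$. The reason is that a clock stays silent with probability $e^{-t}$, and this probability is multiplied by $q^d$. To remove the factor $\log q$ we condition on the clocks and take a fractional moment, a device familiar from the theory of random operators \cite{am}.

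\begin{Defn}
Fix $i$ and $t$. In the notation of (\ref{sum}), a vector $0\neq\xi\in\F_q^{i-1}$ {\bf survives} if $z_d(s)=0$ at every ring $s\leqslant t$ of clock $i-1$. We denote by $u_d(t)$ the probability that some vector of length $d$ survives. It is the same for all $i>d$.
\end{Defn}

\begin{Lemma}\label{survive}
$D(t)\leqslant n\sum_{d=1}^{n-1}u_d(t)$, and $u_d(t)\leqslant q^de^{-t\lambda_d}$.
\end{Lemma}
\begin{proof}
Let $\cG_i$ be generated by $\cF_i$ and the ring times of clock $i-1$. By (\ref{sum}), $\Ex[\theta(\xi\cdot Y_i(t))\,|\,\cG_i]$ is $1$ if $\xi$ survives and $0$ otherwise. So $\Law(Y_i(t)\,|\,\cG_i)$ is uniform unless some vector survives, and the first claim follows from \ref{rows}. We also see that $\xi$ survives with probability $\Ex\,\beta(\xi)$. So the second claim follows from \ref{fourier}.
\end{proof}

\begin{Lemma}\label{small}
If $q<16$, then $u_d(t)\leqslant16^de^{-ct}$.
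\end{Lemma}
\begin{proof}
Since $g_k(1)P_k=P_k$, we have $\|g_k(1)f-f\|^2\leqslant4\|(1-P_k)f\|^2=4\langle f,(1-P_k)f\rangle$. We may choose $a$ with $\tau(a)\neq0$, and then $|a|\geqslant1/16$. So \ref{gap} gives $\lambda_d\geqslant c$, and we apply \ref{survive}.
\end{proof}

For larger $q$ we again follow the last relevant entry on the hook arm. Let $\Pi_l$ be multiplication by the indicator function of the set $A_l$ of vectors whose last nonzero entry is $z_l$, so $\Pi_1+\cdots+\Pi_d=1$. For $\kappa>0$ and $k<d$ let $M_k(\kappa)$ be the $d\times d$-matrix obtained from the identity by replacing the block in rows and columns $k,k+1$ by
\[
\begin{pmatrix}\kappa^2&\kappa\\ \kappa&1\end{pmatrix}.
\]
Let $M_d(\kappa)=\diag(1,\ldots,1,0)$.

\begin{Lemma}\label{blocks}
For $1\leqslant j,k,l\leqslant d$, the operator norm of $\Pi_jP_k\Pi_l$ is at most the $(j,l)$-entry of $M_k(q^{-1/2})$.
\end{Lemma}
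\begin{proof}
For $k=d$ we have $P_d=1-\Pi_d$. For $k<d$ the operator $P_k$ averages over the orbits $\{z+\alpha z_ke_{k+1}\,|\,\alpha\in\F_q\}$. An orbit which meets $A_k$ consists of one point of $A_k$ and $q-1$ points of $A_{k+1}$. Every other orbit lies in a single set $A_l$. Hence $\|\Pi_kP_k\Pi_k\|=q^{-1}$ and $\|P_k\Pi_k\|=\|\Pi_kP_k\|=q^{-1/2}$. The blocks with $j\neq l$ and $\{j,l\}\neq\{k,k+1\}$ vanish, and all blocks have norm at most one.
\end{proof}

\begin{Prop}\label{large}
If $q\geqslant16$, then $u_d(t)\leqslant d\,16^de^{-7t/16}$.
\end{Prop}
\begin{proof}
Number the clocks $i-d,\ldots,i-1$ by $1,\ldots,d$, and condition on their ring times up to time $t$. Let $k_1,\ldots,k_K$ be the numbers of the clocks which ring, in order of time. The conditional probability that $\xi$ survives is $(P_{k_1}\cdots P_{k_K}\one)(z(0))$. So the conditional expectation of the number of survivors of length $d$ is at most $q^dW$, where $W=\|P_{k_1}\cdots P_{k_K}\|$. Put $\zeta=\log16/\log q\in(0,1]$. Then
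\[
u_d(t)\leqslant\Ex\min(1,q^dW)\leqslant\Ex\,(q^dW)^\zeta=16^d\,\Ex\,W^\zeta .
\]
Insert $\Pi_1+\cdots+\Pi_d$ between the factors and at both ends. By \ref{blocks},
\[
W\leqslant\sum_{l_0,\ldots,l_K}\ \prod_{s=1}^KM_{k_s}(q^{-1/2})_{l_{s-1}l_s}.
\]
The function $y\mapsto y^\zeta$ is subadditive on $[0,\infty)$, and $q^{-\zeta/2}=1/4$. Therefore
\[
W^\zeta\leqslant\langle\one,M_{k_1}(\tfrac14)\cdots M_{k_K}(\tfrac14)\one\rangle .
\]
The number $K$ is Poisson with mean $dt$, and the $k_s$ are independent and uniform. So the expectation of the matrix product is $e^{tQ}$, where $Q=\sum_{k=1}^d(M_k(\frac14)-1)$. The matrix $Q$ is tridiagonal. Its diagonal entries are at most $-15/16$, and the entries next to the diagonal equal $1/4$. Thus $e^{tQ}$ has nonnegative entries and $Q\one\leqslant-\frac7{16}\one$ entrywise. It follows that $e^{tQ}\one\leqslant e^{-7t/16}\one$, and hence $\Ex\,W^\zeta\leqslant d\,e^{-7t/16}$.
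\end{proof}

\begin{Theorem}\label{orderq}
There are absolute constants $c_1,C>0$ such that for all $n\geqslant2$ and all prime powers $q$ the uniform walk on $U_n(\F_q)$ has the following properties:
\begin{enumerate}
\item[1)] $D(t)\leqslant n^3\,16^ne^{-c_1t}$ for all $t\geqslant 0$. If $q\geqslant16$, this holds with $7/16$ in place of $c_1$.
\item[2)] $(n-1)/4\leqslant\tmix\leqslant Cn$.
\item[3)] The spectral gap of the walk is at least $c_1$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Part 1) follows from \ref{survive}, \ref{small} and \ref{large}. It implies the upper bound in 2). It also implies 3), since the spectral gap $\lambda$ of a reversible walk on a group satisfies $e^{-\lambda t}\leqslant2D(t)$ for all $t$.

The entry $X_{n1}(t)$ is zero unless the clocks $1,\ldots,n-1$ have rung in this order by time $t$. This happens with the probability that a Poisson variable of mean $t$ is at least $n-1$, which is at most $t/(n-1)$. Under $\pi$ the entry is nonzero with probability at least $1/2$. So $D(t)\geqslant\frac12-t/(n-1)$, which gives the lower bound in 2).
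\end{proof}

\section{Cutoff over large fields}

To find the constant in \ref{orderq} for large $q$ we compare the walk with a card shuffle. A connection with asymmetric exclusion was already noted in \cite{cp}, and the relation between walks on flags and biased shuffles is known from the work of Diaconis and Ram \cite{dr} on Hecke algebras.

\smallskip

Let $s_k=(k,k+1)$ in the symmetric group $\mathfrak S_n$. Let $\ell$ be the length function and $w_0$ the longest element, of length $N=n(n-1)/2$. For $0\leqslant\eta<1/2$ the {\bf biased shuffle} $\sigma^\eta(t)$ starts at the identity. When clock $k$ rings, it moves from $\sigma$ to the shorter of $\sigma,s_k\sigma$ with probability $\eta$, and to the longer one otherwise. Let $T_n$ be the time at which $\sigma^0$ reaches $w_0$. We quote two results.

\begin{Theorem}[Bufetov, Gorin, Romik \cite{bgr}]\label{bgr}
As $n\to\infty$, the variable $(T_n-2n)/(2n)^{1/3}$ converges in law to the GOE Tracy-Widom distribution $F_1$.
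\end{Theorem}

\begin{Theorem}[Labb\'e, Lacoin \cite{ll}]\label{ll}
Fix $0<\eta<1/2$ and $y>2/(1-2\eta)$. As $n\to\infty$, the total variation distance between the law of $\sigma^\eta(yn)$ and the stationary measure tends to zero.
\end{Theorem}

The stationary measure is proportional to $(\eta/(1-\eta))^{N-\ell(\sigma)}$. Under it, $N-\ell(\sigma)$ is a sum of $n$ independent truncated geometric variables with bounded variances and with means at most $\eta/(1-2\eta)$.

\smallskip

Let $B\leqslant GL_n(q)$ be the group of upper triangular matrices. For $u\in U$ define $w(u)\in\mathfrak S_n$ by $u\in Bw(u)B$, and write $w_t=w(X(t))$.

\begin{Lemma}\label{bruhat}
The following holds:
\begin{enumerate}
\item[1)] Let $1/q\leqslant\eta<1/2$. The processes can be coupled so that $\sigma^\eta(t)\leqslant w_t\leqslant\sigma^0(t)$ in the Bruhat order for all $t$.
\item[2)] The drift of $\ell(w_t)$ is at least $(1-1/q)\,1_{\{w_t\neq w_0\}}-(n-1)/q$. In particular $\pi(w\neq w_0)\leqslant(n-1)/(q-1)$.
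\item[3)] Let $u\in U$ with $w(u)=w_0$, and let $K$ be the number of rings up to time $t$. Then $\Prob(X(t)=u,\ K\leqslant4n^2)\leqslant e^{4n^2/q}\,\pi(u)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
A ring of clock $k$ moves the coset $BX$ to one of $q$ distinct cosets, each with probability $1/q$. These are among the $q+1$ right cosets of $B$ in $(B\cup Bs_kB)X$. By the Bruhat decomposition, exactly one of these $q+1$ cosets lies in the double coset of the shorter of $w(X),s_kw(X)$, and the others lie in that of the longer one. So, given the past, $w_t$ moves to the shorter element with probability at most $1/q$, and otherwise to the longer one.

We can therefore mark the rings independently with probability $\eta$ in such a way that $w_t$ moves to the longer element at every unmarked ring. Let $\sigma^\eta$ choose the shorter element exactly at the marked rings. Taking the longer of $\sigma,s_k\sigma$ preserves the Bruhat order, and so does taking the shorter. This gives 1).

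If $w_t\neq w_0$, some $s_k$ increases its length. This gives the bound for the drift in 2). The mean drift under $\pi$ is zero, and the rest of 2) follows.

For 3), condition on the ring times. Consider the walk on the right cosets of $B$ which starts at $B$ and at each ring chooses uniformly among all $q+1$ cosets. Its law is invariant under right multiplication by $B$. So it gives probability at most $q^{-N}=\pi(u)$ to each of the $q^N$ cosets in $Bw_0B$. Every path of $BX$ is $(1+1/q)^K$ times as likely as the same path of this walk, and 3) follows.
\end{proof}

\begin{Theorem}\label{cutoffq}
Consider the uniform walk with $n\to\infty$ and $q=q(n)$.
\begin{enumerate}
\item[1)] If $q/n\to\infty$, then $D(yn)\to1$ for $0\leqslant y<2$, and $D(yn)\to0$ for $y>2$.
\item[2)] If $q/n^2\to\infty$, then $D(2n+x(2n)^{1/3})\to1-F_1(x)$ for every $x\in\R$.
\end{enumerate}
\end{Theorem}
\begin{proof}
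By parts 1) and 2) of \ref{bruhat},
\[
D(t)\geqslant\pi(w=w_0)-\Prob(w_t=w_0)\geqslant\Prob(T_n>t)-\frac{n-1}{q-1}.
\]
With \ref{bgr} this gives the lower bounds in both parts. For the upper bounds note that $\Prob(K\leqslant4n^2)\to1$ uniformly for $t\leqslant3n$.

\smallskip

Suppose $q/n^2\to\infty$, let $t=2n+x(2n)^{1/3}$, and take $\eta=1/q$. With probability $1-o(1)$ no ring up to time $t$ is marked, and then $w_t=\sigma^0(t)$. So the event $\{w_t=w_0,\ K\leqslant4n^2\}$ has probability $F_1(x)+o(1)$. By \ref{bruhat}, the part of the law of $X(t)$ which comes from this event is bounded by $(1+o(1))\pi$. Hence $D(t)\leqslant1-F_1(x)+o(1)$, proving 2).

\smallskip

Now suppose only $q/n\to\infty$. Fix $0<\delta<1/4$ and put $t_1=(2+\delta)n$. Choose $\eta>0$ with $2/(1-2\eta)<2+\delta$ and $\eta/(1-2\eta)<\delta^2$. By \ref{ll}, Chebyshev's inequality and part 1) of \ref{bruhat}, the event
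\[
\Omega=\{N-\ell(w_{t_1})\leqslant\delta^2n\}
\]
has probability $1-o(1)$. On $\Omega$ the length can never exceed its value at time $t_1$ by more than $\delta^2n$. Integrating the drift, we obtain
\[
\Big(1-\frac1q\Big)\int_{t_1}^{t_1+\delta n}\Prob(\Omega,\ w_t\neq w_0)\,dt\leqslant\delta^2n+\delta n\cdot\frac nq .
\]
So there is a deterministic time $t_2\leqslant(2+2\delta)n$ with $\Prob(w_{t_2}\neq w_0)\leqslant\delta+o(1)$.

By part 3) of \ref{bruhat}, the law of $X(t_2)$ then has a part $\rho$ of total mass at least $1-\delta-o(1)$ whose density with respect to $\pi$ is at most $e^{4n^2/q}$. Run the walk from $\rho$ for a further time $\delta n$. By part 3) of \ref{orderq}, the resulting density differs from its mean by at most
\[
\exp(4n^2/q-c_1\delta n)=o(1)
\]
in $L^2(\pi)$. Thus $D((2+3\delta)n)\leqslant\delta+o(1)$. Since $D$ is decreasing and $\delta$ is arbitrarily small, 1) follows.
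\end{proof}

\end{document}
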